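\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Zp}{\mathbb{Z}/p\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spn}{\operatorname{span}}

\title{Singular Matrices over Arbitrary Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an $n$ by $n$ matrix with independent entries in a characteristic zero integral domain, and suppose that no entry takes any value with probability more than $\rho$. We show that the matrix is singular with probability at most $(C\rho)^{n-1}\log^3(2/\rho)$, where $C$ is an absolute constant. No relation between $n$, $\rho$ and the supports of the entries is needed, and the exponent $n-1$ is optimal. In characteristic $p$ the same bound holds with the additional term $C\min\{n,\log p\}/p$.

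As applications, we determine up to logarithmic factors how many singular matrices can be formed from a set of $N$ complex numbers, and we find the corresponding threshold for subsets of $\Zp$. The proof is a reduction to the Szemer\'edi--Trotter theorem in the plane, and it uses no ordering or absolute value on the entries.
\end{abstract}

\section{Introduction}

The vanishing of a determinant is one of the most studied algebraic incidences. Suppose that the entries of an $n$ by $n$ matrix are chosen independently, each taking any given value with probability at most $\rho$. How likely is the matrix to be singular?

Much is known when the distribution of the entries is fixed and $n$ is large. For random signs, Kahn, Koml\'os and Szemer\'edi \cite{KKS} proved an exponential bound, which was improved in \cite{TV,BVW}, and Tikhomirov \cite{Tik} found the correct base. Jain, Sah and Sawhney \cite{JSS} treated all finitely supported real distributions, and Hu, Song and Wu \cite{HSW} recently obtained precise asymptotics for the uniform ones. Vu, Wood and Wood \cite[Theorem 5.1]{VWW} used their mapping theorem to carry an exponential bound to every characteristic zero integral domain. They bound the probability by $\delta^n$, for some $\delta=\delta(\rho)<1$, once $n$ is large in terms of $\rho$ and the size of the support.

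Far less is known when the support is large compared with $n$. For fixed $n$ and entries from an arbitrary set of $N$ real numbers, the best published bound that we know of is $O(N^{-2+2/n})$ \cite{SS}, so the exponent does not even grow with $n$. For entries uniform on $\{-m,\dots,m\}$, a bound $m^{-cn}$ valid for all $m$ and $n$ was proved in \cite{KL}, where an extension to general distributions was conjectured.

In this paper we find the correct power of $\rho$, for all $n$ at once and over every field. Since an integral domain embeds in its field of fractions, we work throughout in a field $F$. We write $p$ for its characteristic when this is positive. In characteristic zero we put $p=\infty$, and all terms with $p$ in the denominator are zero. Constants, including those in the $O$ notation, are absolute unless stated otherwise.

\begin{theorem}\label{main}
There is a constant $C$ with the following property. Let $n\ge2$ and $0<\rho\le1$, and let $M$ be an $n$ by $n$ matrix whose entries are independent, finitely supported random elements of $F$. If no entry takes any value with probability more than $\rho$, then
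\[
\Prob(\det M=0)\le (C\rho)^{n-1}\log^3(2/\rho)+\frac{C\min\{n,\log p\}}{p}.
\]
\end{theorem}

The entries need not have the same distribution. Both terms are necessary in some form. A uniformly random matrix over $\Zp$ is singular with probability at least $1/p$. Next, suppose that $g\in F^\times$ has order at least $N$, and that the entries are uniform on $\{g,g^2,\dots,g^N\}$. For $0\le h<N$, the second row is $g^h$ times the first with probability at least $(N-h)^nN^{-2n}$. Summing over $h$ gives
\begin{equation}\label{lower}
\Prob(\det M=0)\ge \frac{N^{1-n}}{n+1}.
\end{equation}
If $n\ge\log\log(2/\rho)$, the logarithm in Theorem~\ref{main} can be absorbed into $C$. In that range the best possible value of $\delta$ in the theorem of Vu, Wood and Wood is therefore $\rho^{1-1/n}$, up to an absolute constant factor.

Because of the constant $C$, Theorem~\ref{main} says nothing when $\rho$ is close to $1/2$, and it does not recover the results of \cite{Tik,JSS,HSW}. We do not know whether the logarithm can be removed for small $n$. It would also be interesting to know whether corank $k$ has probability about $(C\rho)^{k(n-1)}$ at most, over every field of zero or large characteristic. Our argument does not show this.

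The proof follows the replacement strategy of Kahn, Koml\'os and Szemer\'edi. To show that the rows seldom span a hyperplane containing many of the possible rows, one exhibits another random experiment that finds such a hyperplane much more often. In \cite{KKS,TV,BVW} the comparison is made by Fourier analysis. Here it comes from the Szemer\'edi--Trotter theorem, applied once for each coordinate. Vu, Wood and Wood conjectured that this theorem holds in $\Zp$ for small configurations, and this has now been proved by Lewko \cite{Lewko} and by Miao and Xie \cite{MX}. Lewko's form of it is the only outside result that the proof needs.

Sections~\ref{s:count}--\ref{s:modp} contain applications of Theorem~\ref{main}. In Section~\ref{s:inc} we state the incidence theorem and derive two weighted forms of it. Section~\ref{s:flats} extends them to flats of any dimension, losing only a constant factor per dimension. Theorem~\ref{main} is proved in Section~\ref{s:proof}.

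\section{A counting result for arbitrary sets of entries}\label{s:count}

Singular matrices with entries in an interval of integers were counted by Katznelson \cite{Kat}. Shkredov and Shparlinski considered arbitrary sets, and proved the following.

\begin{theorem}[see Theorem 1.1 in \cite{SS}]
Let $A$ be a set of $N$ real numbers. The number of singular $n$ by $n$ matrices with entries in $A$ is $O(N^{15/2})$ for $n=3$, and $O_n(N^{n^2-2+2/n})$ for $n\ge4$.
\end{theorem}

Theorem~\ref{main} gives the correct exponent for every $n$.

\begin{theorem}\label{count}
Let $A$ be an $N$-element subset of a characteristic zero integral domain, and let $n\ge2$. The number of singular $n$ by $n$ matrices with entries in $A$ is at most
\[
C^{n-1}N^{n^2-n+1}\log^3(2N).
\]
For $A=\{2,4,\dots,2^N\}$ it is at least $N^{n^2-n+1}/(n+1)$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{main} with $\rho=1/N$, and use \eqref{lower}.
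\end{proof}

The same argument applies to the matrices with polynomial entries studied in \cite{MOS}. If the $f_{ij}$ are non-constant polynomials of degree at most $d\le N$ and the $x_{ij}$ range over $\{1,\dots,N\}$, then we may take $\rho=d/N$. So the matrix $(f_{ij}(x_{ij}))$ is singular for at most $(Cd)^{n-1}N^{n^2-n+1}\log^3(2N)$ choices of the $x_{ij}$.

\section{Random matrices with small atoms}\label{s:atoms}

Karingula and Lovett \cite{KL} conjectured that a matrix with independent, identically distributed real entries whose atoms have mass at most $\rho$ is singular with probability at most $\rho^{cn}$, for an absolute constant $c>0$. For fixed $\rho<1$, a bound that is exponentially small in $n$ follows from work of Hunter, Kwan and Sauermann \cite{HKS}; see also \cite{Pol}. For small $\rho$, we obtain the conjecture with an asymptotically optimal exponent.

\begin{theorem}\label{atoms}
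For every $\varepsilon>0$ there is $\rho_0>0$ such that the following holds for all $\rho\le\rho_0$ and all $n\ge2$. If the entries of $M$ are independent complex random variables whose atoms have mass at most $\rho$, then $\Prob(\det M=0)\le\rho^{(1-\varepsilon)(n-1)}$.
\end{theorem}

\begin{proof}
For complex entries, Theorem~\ref{main} holds without the assumption of finite support (see Remark~\ref{borel}). Choose $\rho_0\le1/2$ so that $C\log^3(2/\rho)\le\rho^{-\varepsilon}$ for all $\rho\le\rho_0$.
\end{proof}

\section{Matrices with restricted entries in $\Zp$}\label{s:modp}

Let $A$ be a subset of $\Zp$. How large must $A$ be to guarantee that a random matrix with entries in $A$ is singular with probability $O(1/p)$? For $n=3$, a bound in \cite{SS} shows that $|A|\ge p^{4/5}$ is enough. Related questions are studied in \cite{Vinh} for fixed $n$, and in \cite{Maples} for large $n$.

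\begin{theorem}\label{modp}
Let $n\ge2$, and let $A\subset\Zp$ satisfy $|A|\ge C(p\log^3p)^{1/(n-1)}$. Then a uniformly random $n$ by $n$ matrix with entries in $A$ is singular with probability $O(\min\{n,\log p\}/p)$.
\end{theorem}

\begin{proof}
With $\rho=1/|A|$, the first term in Theorem~\ref{main} is at most $8/p$.
\end{proof}

For fixed $n$ the exponent $1/(n-1)$ cannot be lowered, as one sees by taking $g$ to be a primitive root in \eqref{lower}.

\section{The incidence theorem}\label{s:inc}

The Szemer\'edi--Trotter theorem \cite{ST} was extended to the complex plane by T\'oth \cite{Toth}. We use the following version.

\begin{theorem}[Theorem 1 in \cite{Lewko}]\label{lewko}
The number of incidences between a finite set $P$ of points and a finite set $L$ of lines in $F^2$ is at most
\[
3(|P||L|)^{2/3}+|P|+|L|+2|P||L|/p .
\]
\end{theorem}

The same bound holds in a projective space of any dimension: pass to an infinite extension of $F$ and project generically to an affine plane. It follows that if $|P|\le H$ and $K\ge\max\{2,8H/p\}$, then
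\begin{equation}\label{rich}
\#\{\text{lines containing at least $K$ points of }P\}=O(H^2/K^3+H/K).
\end{equation}
Indeed, for $K\ge4$ the terms $|L|$ and $2|P||L|/p$ add up to at most $K|L|/2$, and for $K<4$ it is enough to count pairs of points.

From now on all measures have finite support, and $|\sigma|$ denotes the total mass of $\sigma$. We call $\sigma$ \emph{$k$-spread} if each of its atoms has mass at most $|\sigma|/k$.

\begin{lemma}\label{weighted}
Let $\mu$ be a measure on a projective space over $F$ with $|\mu|\le1$, and let $k\ge2$. For a line $\ell$, let $s_k(\ell)$ be the largest mass of a $k$-spread measure $\sigma\le\mu$ supported on $\ell$. Then
\[
\sum_{\ell:\ s_k(\ell)\ge256/p}s_k(\ell)\min\{1,k\,s_k(\ell)\}\le C_0
\]
for an absolute constant $C_0$.
\end{lemma}

\begin{proof}
List the points of the support so that their masses satisfy $w_1\ge w_2\ge\cdots$, and extend this sequence by zeros. The letters $H$ and $K$ will run over powers of two. Note that $Hw_H\le1$ and $\sum_HHw_H\le2$.

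Let $r_1<r_2<\cdots$ be the positions in the list of the points on a line $\ell$. The first $\lfloor k/2\rfloor$ of these points carry at most half of any $k$-spread measure on $\ell$, so $s_k(\ell)\le2\sum_{i>k/2}w_{r_i}$. All indices in this sum are at least $2$. We split the sum into three parts:
\begin{itemize}
\item $\alpha(\ell)$ comes from the indices with $i<32r_i/p$;
\item $\beta(\ell)$ comes from the remaining indices with $i^2>r_i$;
\item $\gamma(\ell)$ comes from the remaining indices with $i^2\le r_i$.
\end{itemize}

First, $\alpha(\ell)\le64/p$. This is trivial if $p<32$ or $p=\infty$. Otherwise put $h=\lfloor p/32\rfloor$, and note that $\alpha(\ell)\le\sum_iw_{ih}\le1/h$. Hence, if $s_k(\ell)\ge256/p$, then $s_k(\ell)\le4\beta(\ell)+4\gamma(\ell)$, and so
\[
s_k(\ell)\min\{1,k\,s_k(\ell)\}\le8\beta(\ell)+64k\gamma(\ell)^2 .
\]

Suppose that an index contributing to $\beta(\ell)$ has $H\le r_i<2H$. Then $\ell$ contains at least $\max\{2,\sqrt H,32H/p\}$ of the first $2H$ points. By \eqref{rich} there are $O(\min\{\sqrt H,p\})$ such lines, and by Theorem~\ref{lewko} they have $O(H)$ incidences with these points. Therefore $\sum_\ell\beta(\ell)=O(\sum_HHw_H)=O(1)$.

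Suppose that an index contributing to $\gamma(\ell)$ has $H\le r_i<2H$ and $K\le i<2K$. Then $\ell$ contains at least $K$ of the first $2H$ points. Moreover $K\ge\max\{2,16H/p\}$, $K>k/4$ and $K^2\le2H$. By \eqref{rich} there are $O(H^2/K^2)$ such pairs $(\ell,i)$. The Cauchy--Schwarz inequality bounds $\gamma(\ell)^2$ by $O(k^{-1/2})\sum i^{3/2}w_{r_i}^2$, where the sum is over the indices contributing to $\gamma(\ell)$. Thus
\[
\sum_\ell\gamma(\ell)^2=O\Big(k^{-1/2}\sum_{K>k/4}K^{-1/2}\sum_H(Hw_H)^2\Big)=O(1/k).\qedhere
\]
\end{proof}

The second lemma says that, if no line is heavy, then the line through two random points is seldom much heavier than those points.

\begin{lemma}\label{jump}
Let $\sigma$ be a measure on a projective space over $F$, with $|\sigma|\le1$ and $\sigma(\ell)\le\eta$ for every line $\ell$. Let $\lambda>0$ satisfy $\lambda\ge256/p$. For distinct points $x,y$ spanning a line $\ell$, put
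\[
u(x,y)=\max\{\sigma(x),\sigma(y),\lambda\},\qquad J(x,y)=\sigma(\ell)/u(x,y).
\]
Then, for $k\ge2$, the pairs with $J(x,y)\ge k^3$ have $\sigma\times\sigma$ measure $O(1/k+\eta)$.
\end{lemma}

\begin{proof}
Write $T(\ell,u)=\sum_{z\in\ell}\min\{\sigma(z),u\}$. Among the pairs with $J\ge k^3$, say that $(x,y)$ is of the first kind if $T(\ell,u)\ge ku$ for $u=u(x,y)$, and of the second kind otherwise.

If a line $\ell$ contains pairs of the first kind, let $u$ be the largest value of $u(x,y)$ among them. The measure $\min\{\sigma,u\}$ on $\ell$ is $k$-spread, has mass at least $\lambda$, and agrees with $\sigma$ on the points of all these pairs. So, with $s_k$ defined using $\sigma$, these pairs have measure at most $s_k(\ell)^2$, and $256/p\le s_k(\ell)\le\eta$. Since $s^2\le(1/k+\eta)\,s\min\{1,ks\}$ for $0\le s\le\eta$, Lemma~\ref{weighted} gives the required bound for the first kind.

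Now fix a heaviest point $z(\ell)$ on each line. Let $(x,y)$ be of the second kind, and put $u=u(x,y)$. Fewer than $k$ points of $\ell$ have mass above $u$, and the other points have total mass below $ku$. As $\sigma(\ell)\ge k^3u$, the point $z=z(\ell)$ satisfies $\sigma(z)\ge k^2u/2>u$. In particular $z\ne y$, so $y$ and $z$ determine $\ell$. Fix $y$ and $z$, and let $u$ be the largest value of $u(x,y)$ among the corresponding points $x$. These points have total mass at most $T(\ell,u)<ku\le2\sigma(z)/k$. Multiplying by $\sigma(y)$ and summing over $y$ and $z$ gives at most $2/k$.
\end{proof}

\section{Finding rich flats}\label{s:flats}

Beck \cite{Beck} and Elekes and T\'oth \cite{ET} studied flats by projecting from points of the configuration and applying planar incidence bounds. We use the same idea, but we need weights, and we need to lose only a constant factor at each projection. If $U$ is a subspace of $V$, the \emph{image} in $\PP(V/U)$ of a measure on $\PP(V)$ is obtained by deleting the points of $U$ and projecting the rest.

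\begin{lemma}\label{beck}
There is a constant $A\ge1$ with the following property. Let $V$ have dimension $d$, and let $\sigma$ be a probability measure on $\PP(V)$ whose atoms have mass at most $\lambda$. Put $\eta=1/(4Ad)$ and $\Lambda=e^{Ad}\lambda$, and assume that $\lambda\ge256/p$ and $\Lambda\le\eta$. Draw $y_1,y_2,\dots$ independently from $\sigma$. Then, with probability at least $4^{-d}$, there is a $j$ with $0\le j\le d-2$ such that
\begin{itemize}
\item[(i)] $y_1,\dots,y_j$ span a $j$-dimensional subspace $U_j$, and
\item[(ii)] some line in $\PP(V/U_j)$ supports a measure that is bounded by the image of $\sigma$, has mass at least $\eta$, and has atoms of mass at most $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
As the points are drawn, we maintain a set $G_j$ in the support of $\sigma$, disjoint from $U_j$, and a function $v_j$ from the support to $[0,Ad]$. Let $\sigma_j$ be the image of $\sigma|_{G_j}$ in $\PP(V/U_j)$, and write $\bar x$ for the image of a point $x$. We require:
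\begin{itemize}
\item[(a)] $\sigma_j(\bar x)\le\lambda e^{v_j(x)}$ for $x\in G_j$;
\item[(b)] $\sigma\{x\notin G_j:v_j(x)<Ad\}\le Aj\eta$;
\item[(c)] $\displaystyle\min_{b\ge0}\Big(b+4\int(v_j-b)_+\,d\sigma\Big)\le Aj$.
\end{itemize}
To begin, $U_0=0$, $v_0=0$, and $G_0$ is the whole support.

Suppose that these conditions hold for some $j<d$, and let $b$ attain the minimum in (c). Then $b<Ad$. Also $\sigma\{v_j>b\}\le1/4$, since otherwise increasing $b$ would lower the expression. Together with (b), this shows that
\[
G'=\{x\in G_j:v_j(x)\le b\}
\]
has measure at least $1/2$. The atoms of $\sigma_j$ have mass at most $\Lambda\le1/4$, so $\sigma_j$ is supported on at least two points, and $j\le d-2$. If some line has $\sigma_j$ mass greater than $\eta$, then (ii) holds and we stop. This always happens when $j=d-2$.

Otherwise, apply Lemma~\ref{jump} to $\sigma_j$. For $x,y\in G_j$, say that $x$ is \emph{lost} for $y$ if $\bar x=\bar y$ or $J(\bar x,\bar y)>\eta^{-3}$. Put $\xi(x,y)=(\log J(\bar x,\bar y))_+$ if $x$ is not lost for $y$, and put $\xi=0$ for all other pairs. The lost pairs have measure at most $\Lambda+O(\eta)=O(\eta)$, and
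\[
\iint\xi\,d\sigma\,d\sigma\le\log8+\int_0^{3\log(1/\eta)}O(e^{-t/3}+\eta)\,dt=O(1).
\]
The implied constants do not depend on $A$. So, if $A$ is large enough, Markov's inequality gives a subset of $G'$ of measure at least $1/4$ consisting of points $y$ with
\[
\sigma\{x:x\text{ is lost for }y\}\le A\eta,\qquad\int\xi(x,y)\,d\sigma(x)\le A/4 .
\]

Suppose that $y=y_{j+1}$ falls in this subset. If $x\in G_j$ is not lost for $y$, define
\[
v_{j+1}(x)=\min\big\{Ad,\ \max\{v_j(x),b\}+\xi(x,y)\big\},
\]
and keep $x$ in $G_{j+1}$ provided that $v_{j+1}(x)<Ad$. All other points are left out of $G_{j+1}$ and keep their value of $v_j$. For $x\in G_{j+1}$, the mass $\sigma_{j+1}(\bar x)$ is at most the $\sigma_j$ mass of the line through the images of $x$ and $y$ in $\PP(V/U_j)$. By (a), this is at most $e^{\xi(x,y)}\lambda e^{\max\{v_j(x),b\}}$, which proves (a) for $j+1$. Condition (b) follows from the bound on the lost points. Condition (c) follows from $(v_{j+1}-b)_+\le(v_j-b)_++\xi(\cdot,y)$.

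Each step succeeds with conditional probability at least $1/4$, and there are at most $d-2$ steps.
\end{proof}

For the rest of the paper, fix $n\ge2$ and put
\[
\theta=\min\{n,\log p\}/p .
\]
Suppose that $\sigma\le\mu$ has mass $m$. If we draw $d$ points from $\mu$, the chance that they all come from $\sigma$ is $m^d$. The next proposition says that, when $\sigma$ is $k$-spread, we can do better by a factor of $k$ without knowing $\sigma$.

\begin{proposition}\label{guess}
There are constants $B,C_1\ge1$ with the following property. Let $\dim V\le n+1$, let $\mu$ be a measure on $\PP(V)$ with $|\mu|\le1$, and let $k\ge4$. There is a random subspace $U$ of $V$, spanned by points of the support of $\mu$ and with law depending only on $\mu$ and $k$, such that
\[
\E\Big[\one\{U\subset\spn\sigma,\ \dim U\ge2\}\,(B/m)^{\dim U}\Big]\ge k
\]
for every nonzero $k$-spread measure $\sigma\le\mu$ whose mass $m$ satisfies $C_1\theta\le m\le1/k$.
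\end{proposition}

Here $\spn\sigma$ is the linear span of the support of $\sigma$.

\begin{proof}
We first describe $U$. Choose an integer $d\ge2$ with probability $2^{1-d}$. Put $\lambda=2/k$, define $\eta$ and $\Lambda$ as in Lemma~\ref{beck}, and put $\kappa=\eta/\Lambda$.

If $\kappa<2$, let $U$ be the span of $d$ points drawn from $\mu$. If $\kappa\ge2$, choose $j$ uniformly from $\{0,\dots,d-2\}$ and draw $j$ points from $\mu$, with span $U_j$. Next, choose a line in $\PP(V/U_j)$, giving each line with $s_\kappa(\ell)\ge256/p$ the probability
\[
C_0^{-1}s_\kappa(\ell)\min\{1,\kappa s_\kappa(\ell)\}.
\]
Here $s_\kappa$ is defined using the image of $\mu$, and these probabilities sum to at most $1$ by Lemma~\ref{weighted}. Let $U$ be spanned by the preimage of this line and $d-j-2$ further points drawn from $\mu$. Whenever the probabilities of some choice sum to less than $1$, the remaining probability is assigned to the outcome $U=0$.

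Now let $\sigma$ be given. Let $V'$ be a subspace of least dimension with $\sigma(V')\ge m/2$, and let $d$ be its dimension. Then $V'\subset\spn\sigma$, and $d\ge2$ because $k\ge4$. By minimality, any subspace of $\spn\sigma$ of dimension less than $d$ is enlarged within $\spn\sigma$, with probability at least $m/2$, by a point drawn from $\mu$. It is enough to show that, given this value of $d$, the subspace $U$ is a $d$-dimensional subspace of $\spn\sigma$ with probability at least $km^d/C^d$, for an absolute constant $C$.

If $\kappa<2$, the probability is at least $(m/2)^d$. This suffices, since $k=8Ad\,e^{Ad}\kappa$.

Suppose that $\kappa\ge2$. If $p$ is finite and $C_1$ is large, then $m\ge256/p$, and so $e^d\le k\le1/m\le p$. Thus $d\le2\min\{n,\log p\}$, and a large enough $C_1$ also gives
\[
\eta m/2\ge256/p .
\]
The normalized restriction of $\sigma$ to $V'$ has atoms of mass at most $\lambda$, and $\lambda\ge2m\ge256/p$. So Lemma~\ref{beck} applies to it. For some $j$, conditions (i) and (ii) of that lemma hold with probability at least $4^{-d}/d$. When the $j$ points are drawn from $\mu$ instead, they lie in $V'$ and satisfy these conditions with probability at least $(m/2)^j4^{-d}/d$. In that event, some line in $\PP(V'/U_j)$ has $s_\kappa(\ell)\ge\eta m/2$. Since $\kappa\eta m/2\le km\le1$, this line is chosen with probability at least $C_0^{-1}\kappa(\eta m/2)^2$. Each of the remaining $d-j-2$ points then succeeds with probability at least $m/2$. The product of these probabilities, with the factor $1/(d-1)$ for the choice of $j$, is at least $km^d/C^d$.
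\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

The main step is the following proposition.

\begin{proposition}\label{key}
Let $1\le h\le n$ and $N\ge4$. Let $A_1,\dots,A_h$ be $N$-element subsets of $F$, and let $\mu$ be the uniform probability measure on their product. There is a random subspace $U$ of $F^h$ such that
\begin{equation}\label{keyineq}
\E\Big[\one\{U\subset W\}\,\tau^{-\dim U}\Big]\ge\frac{\tau N^{h-1}}{C_2^{\,h}\log^3N}
\end{equation}
for every linear hyperplane $W$ whose mass $\tau=\mu(W)$ is positive and at least $16C_1\theta$. Here $C_2$ is an absolute constant.
\end{proposition}

Note that $\tau N^h$ is the number of points of the product on $W$. We gain almost this factor in three stages. We split the coordinates into two blocks and a single middle coordinate. Inside each block we apply Proposition~\ref{guess} once per coordinate, to slices of $W$. A last application joins the blocks together. The split is chosen so that each block has many heavy slices.

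Write $W=\{x:\sum_ja_jx_j=0\}$. For $S\subset[h]=\{1,\dots,h\}$, let $F^S$ be the corresponding coordinate subspace, and put
\[
Y_S(x)=\sum_{j\in S}a_jx_j,\qquad f_S(v)=\mu\{Y_S=v\}.
\]
If $a_j\ne0$ for some $j\in S$, then $f_S\le1/N$. Let $\phi(S)$ be the largest $\phi>0$ such that
\[
\sum_{v:\ f_S(v)\ge\phi}f_S(v)^2\ge\tau/16,
\]
and put $\phi(S)=0$ if there is none. Finally, give a subspace $R$ the weight $\omega(R)=(16B/\tau)^{\dim R}$ if $R\subset W$, and $\omega(R)=0$ otherwise. Below, $c$ denotes a positive absolute constant that may change from line to line.

\begin{lemma}\label{block}
For each $S\subset[h]$ there is a random subspace $R_S$ of $F^S$, whose law does not depend on $W$, with the following property. If $W$ is as in Proposition~\ref{key}, all the $a_j$ are nonzero, and $\phi(S)\ge\tau/2$, then
\[
\E\,\omega(R_S)\ge c^{|S|}\,\phi(S)N^{|S|}/\log N .
\]
\end{lemma}

\begin{proof}
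For $S$ empty, take $R_S=0$. Otherwise relabel so that $S=[s]$. We construct subspaces $0=R_0\subset R_1\subset\dots\subset R_s=R_S$ with $R_d\subset F^{[d]}$.

At step $d$, we put $R_d=R_{d-1}$ with probability $1/2$. Otherwise we choose a power of two $k$ with $4\le k\le N$, in such a way that each has probability at least $c(k/N+1/\log N)$. Map $A_1\times\dots\times A_d$ to the projective space of $F\oplus(F^{[d]}/R_{d-1})$ by $x\mapsto(1,x+R_{d-1})$. Apply Proposition~\ref{guess} to the image of the uniform measure, obtaining a subspace $U$, and put
\[
R_d=\{x\in F^{[d]}:(0,x+R_{d-1})\in U\}.
\]
A nonzero $U$ contains a vector with first coordinate $1$, so in that case $\dim R_d=\dim R_{d-1}+\dim U-1$.

We now fix $W$ and find many suitable slices. Write $\phi=\phi(S)$ and $f_d=f_{[d]}$. Let $T=\{v:f_s(v)\ge\phi\}$ and $\pi=\mu\{Y_S\in T\}$. For $0\le d\le s$ define
\[
g_d(v)=\mu\{v+Y_{S\setminus[d]}\in T\},\qquad E_d=\sum_vg_d(v)f_d(v)^2 .
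\]
Then $g_d\le1$ and $\sum_vg_d(v)f_d(v)=\pi$. Moreover,
\begin{equation}\label{ends}
E_0=\pi,\qquad E_s=\sum_{v\in T}f_s(v)^2\ge\max\{\phi\pi,\ \tau/16\}.
\end{equation}

Let $X_v$ be the set of points of $A_1\times\dots\times A_d$ with $Y_{[d]}=v$. It has mass $f_d(v)$. It is the union of $N$ \emph{layers}, one for each value $\alpha$ of $x_d$, of masses $f_{d-1}(v-a_d\alpha)/N$. Let $q_d(v)$ be the sum of the squares of these masses. Since $g_{d-1}(u)$ is the average of $g_d(u+a_d\alpha)$ over $\alpha\in A_d$, we have
\[
\sum_vg_d(v)q_d(v)=E_{d-1}/N .
\]
Put $k_d=NE_d/E_{d-1}$. From $q_d\le f_d^2\le Nq_d$ we get $1\le k_d\le N$, so $E_d$ is non-increasing in $d$. By \eqref{ends},
\begin{equation}\label{telescope}
k_1k_2\cdots k_s=N^sE_s/E_0\ge\phi N^s .
\end{equation}

Call $v$ \emph{good} if $f_d(v)\ge E_d/(4\pi)$ and $q_d(v)\le4f_d(v)^2/k_d$. The values that fail the first condition contribute at most $E_d/4$ to the sum defining $E_d$, and so do those that fail the second. Hence
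\begin{equation}\label{good}
\sum_{v\text{ good}}f_d(v)^2\ge E_d/2 .
\end{equation}
A good $v$ has $f_d(v)\ge\phi/4\ge\tau/8$. Its layers of mass greater than $8f_d(v)/k_d$ have total mass at most $f_d(v)/2$. Deleting them leaves a measure $\sigma_v$ on $X_v$ whose mass $m_v$ satisfies
\[
\tau/16\le f_d(v)/2\le m_v\le1/N,
\]
and whose layers each have mass at most $16m_v/k_d$.

Call step $d$ \emph{active} if $k_d\ge128$. Suppose that it is active, that $R_{d-1}\subset W$, and that the chosen $k$ is the power of two in $(k_d/32,k_d/16]$. The coordinate $x_d$ vanishes on $R_{d-1}$, so different layers have disjoint images. Thus the image of $\sigma_v$ is $k$-spread, and $C_1\theta\le m_v\le1/k$. Let $\mathcal E_v$ be the event that $U$ has dimension at least $2$ and lies in the span of this image. Since $Y_{[d]}$ vanishes on $R_{d-1}$ and equals $v$ on $X_v$, the events $\mathcal E_v$ are disjoint, and each implies $R_d\subset W$. On $\mathcal E_v$ we have
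\[
(B/m_v)^{\dim U}\le\frac{B\tau}{16m_v^2}\,(16B/\tau)^{\dim U-1}.
\]
So Proposition~\ref{guess} and \eqref{good} show that the conditional expectation of $\omega(R_d)/\omega(R_{d-1})$ is at least
\[
\sum_{v\text{ good}}\frac{16m_v^2k}{B\tau}\ \ge\ \frac{2E_dk}{B\tau}\ \ge\ c\,k_d\,\frac{E_d}{E_s},
\]
where the last inequality uses \eqref{ends}.

Taking into account the random choices made at step $d$, we conclude that
\[
\E[\omega(R_d)\mid R_{d-1}]\ge\gamma_d\,\omega(R_{d-1}),
\]
where $\gamma_d=1/2\ge ck_d$ for an inactive step, and
\[
\gamma_d=c\,k_d\,\frac{E_d}{E_s}\Big(\frac{k_d}{N}+\frac1{\log N}\Big)
\]
for an active step. At the first active step $d_0$, if there is one, we use $\gamma_{d_0}\ge ck_{d_0}E_{d_0}/(E_s\log N)$. At the later active steps we use $\gamma_d\ge ck_d\cdot k_d/N$. The extra factors $k_d/N$ have product at least $\prod_{d>d_0}(k_d/N)=E_s/E_{d_0}$. Therefore $\prod_d\gamma_d\ge c^sk_1\cdots k_s/\log N$, and \eqref{telescope} completes the proof.
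\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
We first construct a random subspace that satisfies \eqref{keyineq} whenever
\begin{equation}\label{clean}
a_j\ne0\quad\text{and}\quad\mu(W\cap\{x_j=0\})\le\tau/4\qquad\text{for all }j.
\end{equation}
Choose $z\in[h]$ uniformly, and put $I=\{1,\dots,z-1\}$ and $J=\{z+1,\dots,h\}$. Take $R_I$ and $R_J$ independently from Lemma~\ref{block}, and put $R=R_I\oplus R_J$. With probability $1/2$, let $U=R$. Otherwise choose a power of two $k$ uniformly from $[4,N^h]$. Apply Proposition~\ref{guess} to the image of $\mu$ in $\PP(F^h/R)$, and let $U\subset F^h$ be the preimage of the resulting subspace.

Fix $W$ satisfying \eqref{clean}, and let $\nu$ be $\mu$ conditioned on $W$. For $S\subset[h]$ with complement $S^c$, we have
\[
\nu\{Y_S=v\}=f_S(v)f_{S^c}(-v)/\tau .
\]
Write $\Phi_S(x)=f_S(Y_S(x))$. By the maximality of $\phi(S)$,
\[
\nu\{\Phi_S>\phi(S),\ \Phi_S\ge\Phi_{S^c}\}\le\frac1\tau\sum_{v:\ f_S(v)>\phi(S)}f_S(v)^2<\frac1{16}.
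\]
Applying this to both $S$ and $S^c$, we find that
\begin{equation}\label{balanced}
\phi(S)\ge\phi(S^c)\quad\text{implies}\quad\nu\{\Phi_S>\phi(S)\}\le1/8\quad\text{and}\quad\phi(S)\ge\tau/2 .
\end{equation}
The last conclusion holds because $\nu\{\Phi_S<\tau/2\}\le\frac12\sum_vf_{S^c}(-v)=\frac12$.

We have $\phi(\emptyset)=1$ and $\phi([h])\le1/N$. So there is a least $z\ge1$ with $\phi([z])<\phi([z]^c)$. Condition on this value of $z$ being chosen. Then \eqref{balanced} applies to both $I$ and $J$. By \eqref{clean} and \eqref{balanced}, the set
\[
G=\{x\in W:\ \Phi_I(x)\le\phi(I),\ \Phi_J(x)\le\phi(J),\ x_z\ne0\}
\]
has $\tau/2\le\mu(G)\le\tau$.

Suppose that $R\subset W$. Then $Y_I$, $Y_J$ and $x_z$ all vanish on $R$, so $G$ is disjoint from $R$. If $x,x'\in G$ have the same image in $\PP(F^h/R)$, then the vector $(Y_I,Y_J,x_z)$ at $x'$ is a scalar multiple of the same vector at $x$. Fix $x$. Since $x_z\ne0$, the scalar is determined by $x'_z$, which takes at most $N$ values. Each value that occurs accounts for mass at most $\phi(I)\phi(J)/N$. So the image of $\mu|_G$ has atoms of mass at most $\phi(I)\phi(J)$.

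Put $k_*=\tau/(\phi(I)\phi(J))$, and note that $k_*\le4/\tau\le4N^h$. If $k_*\ge32$, let $k$ be the power of two in $(k_*/8,k_*/4]$. The image of $\mu|_G$ is then $k$-spread, and its mass lies between $C_1\theta$ and $1/k$. Proposition~\ref{guess} gives
\[
\E[\omega(U)\mid R]\ge\frac{c\,k_*}{h\log N}\,\omega(R).
\]
If $k_*<32$, the same inequality follows from the outcome $U=R$. Combining it with Lemma~\ref{block}, and including the factor $1/h$ for the choice of $z$, we get
\[
\E\,\omega(U)\ge\frac{c^h}{\log^3N}\,\phi(I)N^{|I|}\,\phi(J)N^{|J|}\,k_*=\frac{c^h\,\tau N^{h-1}}{\log^3N}.
\]
Since $\dim U\le h$, this proves \eqref{keyineq} under the assumption \eqref{clean}.

To remove the assumption, choose an ordered partition $[h]=Z\cup K\cup S$ uniformly at random, with empty parts allowed. Let $U=F^K\oplus U_S$, where $U_S\subset F^S$ is the random subspace just constructed for the coordinates in $S$, and $U_\emptyset=0$.

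Given $W$, consider the following partition, which is chosen with probability $3^{-h}$. The set $Z$ maximizes $4^{|Z|}\mu(W\cap\{x_j=0\text{ for all }j\in Z\})$, and $K=\{j\notin Z:a_j=0\}$. Then $\tau'=f_S(0)$ is the conditional probability of $W$ given that the coordinates in $Z$ vanish. Comparing $Z$ with the empty set gives
\[
\tau'\ge(N/4)^{|Z|}\tau\ge\tau .
\]
If $S$ is nonempty, then comparing $Z$ with $Z\cup\{j\}$ shows that the hyperplane $W\cap F^S$ of $F^S$, which has mass $\tau'$, satisfies \eqref{clean}. Therefore
\[
\E\big[\one\{U_S\subset W\}\,\tau^{-\dim U_S}\big]\ge c^h\,\tau'N^{|S|-1}/\log^3N .
\]
This also holds if $S$ is empty, since then $\tau'=1$. Finally, $F^K\subset W$ and $\tau^{-|K|}\ge N^{|K|}$. Multiplying these estimates gives \eqref{keyineq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The bound is trivial for $\rho>1/4$ if $C$ is large. So assume that $N=\lfloor1/\rho\rfloor\ge4$.

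We first reduce to uniform distributions. For each entry, divide $[0,1)$ into half-open intervals, one for each value of the entry, with lengths equal to the probabilities of the values. Choose $u$ uniformly in $[0,1/N)$. The intervals have length at most $1/N$, so the points $u,u+1/N,\dots,u+(N-1)/N$ select $N$ distinct values. A uniformly random one of these values has the distribution of the entry. Making these choices of $u$ independently and conditioning on them, we may assume that each entry is uniform on a set of size $N$.

Let $X_1,\dots,X_n$ be the rows of $M$. For $0\le j<n$, let $Q_j$ be the probability that $X_1,\dots,X_j$ are linearly independent and their span $V$ contains $X_{j+1}$. Then $\Prob(\det M=0)=\sum_jQ_j$.

For each $j$-dimensional subspace $V$, fix a set $T$ of $j+1$ coordinates such that the projection to $F^T$ is injective on $V$. The image of $V$ is a hyperplane $W$ of $F^T$. Write $X_i^T$ for the projection of $X_i$, and put $\tau(W)=\max_i\Prob(X_i^T\in W)$. A vector of $V$ is determined by its projection, so
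\[
\Prob(X_{j+1}\in V)\le\tau(W)N^{-(n-j-1)}.
\]
It follows that
\begin{equation}\label{Qj}
Q_j\le N^{-(n-j-1)}\Big(16C_1\theta+\sum_{|T|=j+1}\ \sum_W\tau(W)P(W)\Big).
\end{equation}
Here the inner sum runs over the hyperplanes $W$ of $F^T$ with $\tau(W)>16C_1\theta$, and $P(W)$ is the probability that $X_1^T,\dots,X_j^T$ span $W$.

Fix $T$. Choose $i\in[n]$ uniformly, and let $U$ be the random subspace that Proposition~\ref{key} provides for the distribution of $X_i^T$, taken independently of $M$. For every $W$ in the sum,
\begin{equation}\label{use}
\tau(W)\le nC_2^{\,n}N^{-j}\log^3N\cdot\E\big[\one\{U\subset W\}\,\tau(W)^{-\dim U}\big].
\end{equation}

We now make the replacement, as in \cite{KKS}. Let $U$ be a fixed $s$-dimensional subspace of $W$. If $X_1^T,\dots,X_j^T$ span $W$, then some $j-s$ of them span $W$ together with $U$, and the other $s$ lie in $W$. By independence of the rows,
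\[
\tau(W)^{-s}P(W)\le\sum_{S\subset[j]}\Prob\big(U+\spn\{X_i^T:i\in S\}=W\big).
\]
For fixed $U$, the right side sums to at most $2^j$ over all $W$. So multiplying \eqref{use} by $P(W)$ and summing gives
\[
\sum_W\tau(W)P(W)\le n(2C_2)^nN^{-j}\log^3N .
\]
There are at most $2^n$ choices of $T$. Substituting into \eqref{Qj} and summing over $j$, we obtain
\[
\Prob(\det M=0)\le32C_1\theta+n^2(4C_2)^nN^{1-n}\log^3N .
\]
Since $1/(2\rho)\le N\le1/\rho$ and $n\ge2$, the theorem follows.
\end{proof}

\begin{remark}\label{borel}
Finite support was used only in the reduction to uniform distributions. For a real random variable whose atoms have mass at most $1/N$, evaluate its quantile function at $u,u+1/N,\dots,u+(N-1)/N$. For almost every $u$ this gives $N$ distinct values, so the reduction still applies. A Borel isomorphism between $\mathbb C$ and $\mathbb R$ gives the same reduction for complex random variables.
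\end{remark}

\begin{thebibliography}{99}

\bibitem{Beck} J. Beck, On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H os in combinatorial geometry, \emph{Combinatorica} 3 (1983), 281--297.

\bibitem{BVW} J. Bourgain, V. H. Vu and P. M. Wood, On the singularity probability of discrete random matrices, \emph{J. Funct. Anal.} 258 (2010), 559--603.

\bibitem{ET} G. Elekes and C. D. T\'oth, Incidences of not-too-degenerate hyperplanes, \emph{Proc. 21st Symposium on Computational Geometry} (2005), 16--21.

\bibitem{HSW} X. Hu, Z. Song and X. Wu, Sharp singularity asymptotics for discrete random matrices, arXiv:2609.39463.

\bibitem{HKS} Z. Hunter, M. Kwan and L. Sauermann, Exponential anticoncentration of the permanent, preprint, 2025.

\bibitem{JSS} V. Jain, A. Sah and M. Sawhney, Singularity of discrete random matrices, \emph{Geom. Funct. Anal.} 31 (2021), 1160--1218.

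\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi, On the probability that a random $\pm1$-matrix is singular, \emph{J. Amer. Math. Soc.} 8 (1995), 223--240.

\bibitem{KL} S. R. Karingula and S. Lovett, Singularity of random integer matrices with large entries, arXiv:2010.12081.

\bibitem{Kat} Y. R. Katznelson, Singular matrices and a uniform bound for congruence groups of $SL_n(\mathbb Z)$, \emph{Duke Math. J.} 69 (1993), 121--136.

\bibitem{Lewko} M. Lewko, A Szemer\'edi--Trotter theorem in arbitrary fields, arXiv:2609.27023.

\bibitem{Maples} K. Maples, Singularity of random matrices over finite fields, arXiv:1012.2372.

\bibitem{MX} C. Miao and R. Xie, The Szemer\'edi--Trotter estimate in finite field with its applications, arXiv:2609.35190.

\bibitem{MOS} A. Mohammadi, A. Ostafe and I. E. Shparlinski, On some matrix counting problems, arXiv:2310.05038.

\bibitem{Pol} A. R. Polavarapu, Exponential rank bounds for random matrices, arXiv:2606.25204.

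\bibitem{SS} I. D. Shkredov and I. E. Shparlinski, On the determinants of matrices with elements from arbitrary sets, arXiv:2408.04350.

\bibitem{ST} E. Szemer\'edi and W. T. Trotter, Extremal problems in discrete geometry, \emph{Combinatorica} 3 (1983), 381--392.

\bibitem{TV} T. Tao and V. Vu, On the singularity probability of random Bernoulli matrices, \emph{J. Amer. Math. Soc.} 20 (2007), 603--628.

\bibitem{Tik} K. Tikhomirov, Singularity of random Bernoulli matrices, \emph{Ann. of Math.} 191 (2020), 593--634.

\bibitem{Toth} C. D. T\'oth, The Szemer\'edi--Trotter theorem in the complex plane, \emph{Combinatorica} 35 (2015), 95--126.

\bibitem{Vinh} L. A. Vinh, Distribution of determinant of matrices with restricted entries over finite fields, arXiv:0903.2508.

\bibitem{VWW} V. H. Vu, M. M. Wood and P. M. Wood, Mapping incidences, arXiv:0711.4407.

\end{thebibliography}

\end{document}
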